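\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\un}{\mathbf 1}
\newcommand{\bp}{\mathbf p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\sT}{\mathsf T}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\eps}{\varepsilon}
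\DeclareMathOperator{\Tr}{Tr}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\nopagebreak\smallskip\noindent}

\begin{document}

\title[Long time stability for Coulomb fermions]{Long time stability of collisionless equilibria for many fermions with Newton or Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger dynamics of $N$ fermions in $\RR^3$ interacting through the potential $\pm1/|x|$, with no cutoff. We prove that the compactly supported spherical galactic models which decrease with the microscopic energy remain orbitally stable under this many-body dynamics during $N^\alpha$ crossing times, for every $\alpha<1/81$. The same holds for monotone steady states of electrons around point nuclei. The proof carries the generalized rearrangement method over to a system which has no Casimir invariants. Its main step, valid also far from equilibrium, shows that the Casimir constraints survive as inequalities on this time scale.
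\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The many-body Coulomb problem}
This paper concerns the lifetime of a stable steady state of the Vlasov--Poisson system in the particle system that it is meant to describe. Kinetic theory predicts that such a state survives until the collisional relaxation time, of the order of $N/\log N$ crossing times \cite{BT}. General mean-field theorems, on the other hand, hold on fixed time intervals or have errors which grow at least exponentially in time, and they say nothing beyond $t\sim\log N$. Caglioti and Rousset \cite{CR1,CR2} used stability to pass this barrier: for classical particles with a smooth interaction, they showed that certain stable states last until times of order $N^{1/8}$. Progress on the collisional correction itself can be found in \cite{DSR,BLB}. For fermions, the Vlasov and Hartree--Fock equations were derived for regular potentials in \cite{NS,Sp,BPS,BJPSS}. The Coulomb potential is treated in \cite{PRSS} under an assumption on the Hartree--Fock solution, and in \cite{CLS} on a vanishing time interval or with a cutoff. We know of no lower bound by a power of $N$, classical or quantum, on the lifetime of a general non-thermal equilibrium with the true interaction $\pm 1/|x|$. We prove such a bound here for fermions, starting from the rearrangement method developed in \cite{LMR} for galaxies and in \cite{LLM} for the HMF model.

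Let $\mathfrak H_N$ be the space of antisymmetric functions in $L^2(\RR^{3N})$. The wave function solves $i\hbar\partial_t\Psi=H\Psi$, where $H=K+V_\ext+V$ and
\begin{equation}\label{ham}
K=-\frac{\hbar^2}{2}\sum_j\Delta_j,\qquad V_\ext=\sum_j\phi_\ext(x_j),\qquad V=\frac\kappa N\sum_{j<k}\frac1{4\pi|x_j-x_k|}.
\end{equation}
We fix $\Lambda>0$ and define $\hbar$ by $(2\pi\hbar)^3\Lambda N=1$, so that $\Lambda$ is the largest phase space density allowed by the Pauli principle. Two cases are considered:
\begin{itemize}
\item[(G)] gravitating fermions: $\kappa=-1$ and $\phi_\ext=0$;
\item[(E)] electrons around fixed nuclei: $\kappa=1$ and $\phi_\ext(x)=-\sum_a c_a/(4\pi|x-y_a|)$, a finite sum with $c_a>0$.
\end{itemize}
In case (G), and in case (E) with one nucleus of charge $c_1N$, the scaling is no restriction. By homogeneity, \eqref{ham} is the usual nonrelativistic Hamiltonian of spinless particles in suitable units.

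The corresponding kinetic model is
\[
\partial_tf+v\cdot\nabla_xf-\nabla(\phi_\ext+\phi_f)\cdot\nabla_vf=0,\qquad \phi_f=\frac{\kappa}{4\pi|x|}*\rho_f,\qquad\rho_f=\int f\,dv .
\]
It conserves the Casimir functionals $\int\Phi(f)$ and the energy
\[
\cH(f)=\cK(f)+\int\phi_\ext\,\rho_f+\frac12\int\phi_f\,\rho_f,\qquad \cK(f)=\iint\frac{|v|^2}2f\,dxdv .
\]
The Schr\"odinger flow conserves the energy, but not the Casimir functionals of the one-particle density. Finding a substitute for them is our main task.

\subsection{Statement of the main results}
Throughout the paper, $f_0$ is a probability density on $\RR^6$ with $f_0\le\Lambda$ and $\cK(f_0)<\infty$, and $\cH_0=\cH(f_0)$.

\begin{assumption}[Steady state]\label{hypF}
We have $f_0=F(e_0)$ with $e_0=\frac{|v|^2}2+\phi_\ext+\phi_{f_0}$, where $F$ is nonincreasing and vanishes on $[e_*,+\infty)$ for some $e_*<0$. In case {\rm(G)}, we require in addition that $f_0$ is continuous with compact support, and that $F$ is continuous on $\RR$ and of class $C^1$ with $F'<0$ on $(-\infty,e_*)$.
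\end{assumption}

\noindent{\bf Examples.} In case (G), this is the class treated in \cite{LMR}. It contains the polytropes $F(e)=A(e_*-e)_+^k$ with $0<k<7/2$ and the King models $F(e)=A(\exp(\beta(e_*-e))-1)_+$. In case (E), the choice $F=\Lambda\un_{e<e_*}$ gives the Thomas--Fermi ground state of an ion \cite{LSi}. Other profiles describe macroscopically excited states, which the Pauli principle alone does not protect.

\medskip
We observe a wave function in phase space by means of coherent states. Fix a real $\vartheta\in C_c^\infty(\RR^3)$, supported in the unit ball, with $\|\vartheta\|_{L^2}=1$. For $z=(q,v)\in\RR^6$ and $Z=(z_1,\dots,z_N)$, set
\[
\varphi_z(x)=\hbar^{-3/4}\vartheta\Big(\frac{x-q}{\sqrt\hbar}\Big)e^{iv\cdot x/\hbar},\qquad
\sT\Psi(Z)=(2\pi\hbar)^{-3N/2}\langle\varphi_{z_1}\otimes\dots\otimes\varphi_{z_N},\Psi\rangle .
\]
By Plancherel's theorem $\sT$ is an isometry, so the Husimi measure $\PP_\Psi=|\sT\Psi|^2dZ$ has mass $\|\Psi\|^2$. It is the law of the outcome of a joint measurement of all the particles. We write $\mu_Z=\frac1N\sum\delta_{z_j}$ and, for $x\in\RR^{3N}$, $\mu_x=\frac1N\sum\delta_{x_j}$. A mixed state is regarded as a wave function with values in $\ell^2$, all operators acting componentwise.

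\begin{assumption}[Initial state]\label{hypO}
Let $\gamma=N\int f_0(z)|\varphi_z\rangle\langle\varphi_z|dz$. The normalized states $\Omega=\Omega_N$ satisfy:
\begin{itemize}
\item[(i)] there is $\eps_N\to0$ such that $\langle\Omega,(1+b)^{\otimes N}\Omega\rangle\le\exp(\Tr(\gamma b)+N\eps_N)$ for all operators $0\le b\le1$ on $L^2(\RR^3)$;
\item[(ii)] $\|\un(H>N(\cH_0+\sigma))\Omega\|\to0$ for every $\sigma>0$;
\item[(iii)] $\langle\Omega,(K+|x|^2)\Omega\rangle\le N^C$ for some constant $C$.
\end{itemize}
\end{assumption}

The standard example is the quasi-free state built on $f_0$, or on a small perturbation of it, conditioned to have $N$ particles. This is the fermionic analogue of an independent sample, and it is treated in the Appendix.

We use the distance $d(\mu,\nu)=\sup\{\int a\,d(\mu-\nu):|a|\le1,\ \mathrm{Lip}(a)\le1\}$. Let $\cO$ be the set of spatial translates of $f_0$ in case (G), and let $\cO=\{f_0\}$ in case (E).

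\begin{theorem}[Orbital stability]\label{thmstab}
Under Assumptions \ref{hypF} and \ref{hypO}, for all $0<\alpha<1/81$ and $\eps>0$,
\[
\lim_{N\to\infty}\ \sup_{|t|\le N^\alpha}\ \PP_{e^{-itH/\hbar}\Omega}\big(d(\mu_Z,\cO)\ge\eps\big)=0 .
\]
\end{theorem}

To state the substitute for the Casimir invariants, let $f_0^\sharp$ be the decreasing rearrangement of $f_0$ on $\RR_+$. For $g\ge0$, we write $g\prec f_0$ if
\[
\int_Sg\le\int_0^{|S|}f_0^\sharp\qquad\mbox{for all measurable }S\subset\RR^6 .
\]
This is equivalent to $\int(g-s)_+\le\int(f_0-s)_+$ for all $s\ge0$, and it implies $\|g\|_{L^p}\le\|f_0\|_{L^p}$ for $1\le p\le\infty$. For $0<\lambda\le1$, we tile $\RR^6$ by cubes $Q$ of side $\lambda$ and lower the histogram of a measure $\mu$ by $\lambda$:
\[
[\mu]_\lambda=\sum_Q\Big(\frac{\mu(Q)}{|Q|}-\lambda\Big)_+\un_Q,\qquad\cM_\lambda=\{Z:[\mu_Z]_\lambda\prec f_0\}.
\]

\begin{theorem}[Persistence of the Casimir constraints]\label{thmcas}
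Let Assumption \ref{hypO} hold, with $f_0$ not necessarily stationary. Let $0<\alpha<1/81$, $0<\lambda\le1$, $\chi\in C_c^\infty(\RR)$ and $\Psi(t)=e^{-itH/\hbar}\chi(H/N)\Omega$. Then
\[
\sup_{|t|\le N^\alpha}\PP_{\Psi(t)}(Z\notin\cM_\lambda)=O(N^{-\infty}).
\]
Without the factor $\chi(H/N)$, the same supremum tends to $0$.
\end{theorem}

Here $O(N^{-\infty})$ means $O(N^{-A})$ for every $A$. Theorem \ref{thmcas} is a many-body form of the mixing theorem of \cite{THL} and of the Tremaine--Gunn bound \cite{TG}. It applies in particular to unstable data.

\begin{remark}
The exponent $1/81$ is far from the value $1$ predicted by kinetic theory, and we do not claim that it is optimal. The proof uses both the Pauli principle and the size of $\hbar$, so it does not cover the classical $N$-body problem.
\end{remark}

The method of \cite{LMR,LLM} compares a density with the rearrangement of $f_0$ along the microscopic energy of its own field. We shall see that this comparison only needs the inequality $g\prec f_0$. It leads to the following static statement, where $D(\rho)=\inf_{f\in\cO}d(\rho,\rho_f)$ and, for $x\in\RR^{3N}$, $D(x)=D(\mu_x)$. We denote by $q\in\RR^{3N}$ the positions of $Z$, so that $D(q)\le d(\mu_Z,\cO)$.

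\begin{proposition}\label{static}
Under Assumption \ref{hypF}, there is $\delta>0$ with the following property. For every $\eps>0$ there is $\eta\in(0,1]$, and for every $\sigma\in(0,1]$ there is then $\lambda\in(0,1]$, such that any sequence or subsequence of normalized states $\Phi_N$ with
\[
\langle\Phi_N,H\Phi_N\rangle\le N(\cH_0+3\sigma),\qquad\PP_{\Phi_N}\big(Z\in\cM_\lambda,\ D(q)\le\delta\big)\to1
\]
satisfies $\limsup\PP_{\Phi_N}(d(\mu_Z,\cO)\ge\eps)\le5\sigma/\eta$.
\end{proposition}

The idea behind Theorem \ref{thmcas} is that a product unitary $U^{\otimes N}$ violates the constraints only with probability $e^{-cN}$, whatever $U$ is. It is therefore enough to approximate the propagator by a linear combination of such operators whose coefficients have total modulus $e^{o(N)}$. No solution of the Vlasov or Hartree equation is followed.

Section \ref{sec2} contains the rearrangement argument. In Section \ref{sec3}, we estimate the interaction on states of energy $O(N)$ and prove Proposition \ref{static}. The approximation of the propagator is built in Section \ref{sec4}, and Theorem \ref{thmcas} is proved in Section \ref{sec5}. Constants $C,c>0$ never depend on $N$, and operator inequalities are understood as quadratic forms on $\mathfrak H_N$. We write $p_j=-i\hbar\nabla_j$ and $\bp=(p_1,\dots,p_N)$.

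\subsection{Proof of the orbital stability}
Let us deduce Theorem \ref{thmstab} from Theorem \ref{thmcas} and Proposition \ref{static}. Since the latter is a local statement, we have to exclude tunnelling out of a neighbourhood of $\cO$. We use the bound $H\ge\frac12K-CN$ of Lemma \ref{pauli}. We also use that the law of $q$ under $\PP_\Psi$ is obtained from $|\Psi(x)|^2dx$ by moving each $x_j$ by at most $\sqrt\hbar$, which changes $D$ by at most $\sqrt\hbar$.

Fix $\eps\le\delta/8$, the corresponding $\eta$, a number $\sigma\le\eta/10$ and the corresponding $\lambda$. Choose $\chi\in C_c^\infty(\RR;[0,1])$ equal to $1$ on $[-C,\cH_0+\sigma]$ and to $0$ on $[\cH_0+2\sigma,+\infty)$. By Assumption \ref{hypO} (ii), $\Psi(t)=e^{-itH/\hbar}\chi(H/N)\Omega$ differs from $e^{-itH/\hbar}\Omega$ by $o(1)$, uniformly in $t$. Set
\[
P=\un\big(H\le N(\cH_0+2\sigma)\big),\qquad P'=\un\big(H>N(\cH_0+3\sigma)\big).
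\]

\step{Step 1: Cutoff functions.}
The function $D$ is $1/N$-Lipschitz in each $x_j$. Take a fixed Lipschitz function of $D$ with values in $[0,1]$, and mollify it in each $x_j$ at a fixed scale much smaller than $\eps$. We obtain a smooth symmetric function $\theta$ with $|\nabla_j\theta|+|\Delta_j\theta|\le C/N$. Since $[H,\theta]=-i\hbar\nabla\theta\cdot\bp-\frac{\hbar^2}2\Delta\theta$ and $\|\bp P\|\le C\sqrt N$,
\begin{equation}\label{comm}
\|[H,\theta]P\|\le C\hbar .
\end{equation}
Let $Y=P'\theta P$, $H'=H+CN\ge0$ and $a=N(\cH_0+2\sigma+C)$. The identity $H'Y=YH'+P'[H,\theta]P$ gives $(a+\sigma N)\|Y\|\le a\|Y\|+C\hbar$, hence
\begin{equation}\label{sylv}
\|P'\theta P\|\le C\hbar/N .
\end{equation}
Moreover $|\theta(x)-\theta(q)|\le C\sqrt\hbar$ when $\max_j|x_j-q_j|\le\sqrt\hbar$. Plancherel's theorem in the velocity variables then yields
\begin{equation}\label{husimi}
\|\sT(\theta\Psi)-\theta(q)\sT\Psi\|\le C\sqrt\hbar\,\|\Psi\|\le CN^{-1/6}\|\Psi\|.
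\end{equation}

\step{Step 2: An intermediate shell is almost empty.}
We claim that, for $N$ large,
\begin{equation}\label{shell}
\sup_{|t|\le N^\alpha}\|\un_{3\eps\le D\le6\eps}\Psi(t)\|\le N^{-1/7}.
\end{equation}
Suppose that this fails along a subsequence, at times $t_N$. Take $\theta$ equal to $1$ on $\{3\eps\le D\le6\eps\}$ and supported in $\{2\eps\le D\le7\eps\}$. Then $\|\theta\Psi(t_N)\|\ge N^{-1/7}$. By \eqref{husimi} and Theorem \ref{thmcas},
\[
\|\un_{Z\notin\cM_\lambda}\sT(\theta\Psi(t_N))\|\le CN^{-1/6}=o\big(\|\theta\Psi(t_N)\|\big),
\]
and $\eps\le D(q)\le8\eps\le\delta$ on the support of $\sT(\theta\Psi(t_N))$. Let $\Phi_N$ be the normalization of $(1-P')\theta\Psi(t_N)$. By \eqref{sylv}, it differs by $o(1)$ from the normalization of $\theta\Psi(t_N)$. Thus $\Phi_N$ satisfies the hypotheses of Proposition \ref{static}, while $\PP_{\Phi_N}(d(\mu_Z,\cO)\ge\eps)\to1$. This contradicts $5\sigma/\eta\le1/2$.

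\step{Step 3: Conclusion.}
Now take $\theta=0$ on $\{D\le4\eps\}$ and $\theta=1$ on $\{D\ge5\eps\}$. The function $[H,\theta]\Psi(t)$ is supported in the shell, so \eqref{comm} and \eqref{shell} give
\[
\Big|\frac d{dt}\langle\Psi(t),\theta\Psi(t)\rangle\Big|\le CN^{-1/7}\qquad\mbox{for }|t|\le N^\alpha .
\]
By Lemma \ref{LD} below, $d(\mu_Z,f_0)\to0$ in probability under $\PP_\Omega$, so $\langle\Psi(0),\theta\Psi(0)\rangle\to0$. As $\alpha<1/7$, we get $\langle\Psi(t),\theta\Psi(t)\rangle\to0$ uniformly for $|t|\le N^\alpha$. Together with Theorem \ref{thmcas}, this shows that Proposition \ref{static} applies to $\Psi(t_N)/\|\Psi(t_N)\|$ for any $|t_N|\le N^\alpha$. The upper limit of the supremum in Theorem \ref{thmstab} is therefore at most $5\sigma/\eta$. We conclude by letting $\sigma\to0$.\qed

\section{The reduced energy functional}\label{sec2}

We shall use the regularized kernel
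\begin{equation}\label{well}
w_\ell(x)=\frac1{2\pi^{3/2}}\int_\ell^\infty e^{-|x|^2/r^2}\frac{dr}{r^2},\qquad0<\ell\le1 .
\end{equation}
It is smooth, and its Fourier transform is $c|\xi|^{-2}e^{-\ell^2|\xi|^2/4}$. For $\ell=0$, formula \eqref{well} gives $1/(4\pi|x|)$. Consequently,
\begin{equation}\label{short}
0\le\frac1{4\pi|x|}-w_\ell(x)\le C\frac{e^{-|x|/\ell}}{|x|}.
\end{equation}
The right-hand side is at most $C\ell/|x|^2$. Its norms in $L^{5/2}$ and $L^2$ are $C\ell^{1/5}$ and $C\ell^{1/2}$. In the rest of this section, Assumption \ref{hypF} is in force.

\subsection{Rearrangements with respect to the microscopic energy}
Let $e$ be a function on $\RR^6$ such that $\{e<s\}$ has finite measure for $s<0$. Let $f$ be a nonincreasing function of $e$, equimeasurable with $f_0$, vanishing on $\{e\ge0\}$ and with $ef\in L^1$. Then $\int_{e<s}f=\int_0^{|\{e<s\}|}f_0^\sharp$. Since $e\ge-\int_{-\infty}^0\un_{e<s}\,ds$, with equality where $f>0$, every $g\prec f_0$ satisfies
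\begin{equation}\label{bathtub}
\int e\,(g-f)\ge\int_{-\infty}^0\Delta_g(s)\,ds,\qquad\mbox{where}\quad\Delta_g(s)=\int_{e<s}(f-g)\in[0,1].
\end{equation}

In case (G), let $\phi=\phi_g$, where $g\ge 0$ is a nonzero function in $L^1\cap L^\infty$ with $\cK(g)<\infty$. Following \cite{LMR}, we set $e=\frac{|v|^2}2+\phi$, $a_\phi(s)=|\{e<s\}|$ and
\[
f_0^{*\phi}=f_0^\sharp(a_\phi(e))\un_{e<0},\qquad\cJ(\phi)=\frac12\|\nabla\phi\|_{L^2}^2+\int e\,f_0^{*\phi}.
\]
We need the following facts from \cite[Section 2 and Proposition 3.1]{LMR}. The function $f_0^{*\phi}$ is equimeasurable with $f_0$, and $\cJ(\phi_{f_0})=\cH_0$. There are $c_0,\delta_*>0$ such that, if $\|\phi-\phi_{f_0}\|_{L^\infty}+\|\nabla\phi-\nabla\phi_{f_0}\|_{L^2}<\delta_*$, then
\begin{equation}\label{LMR}
\cJ(\phi)-\cH_0\ge c_0\inf_{y\in\RR^3}\|\nabla\phi-\nabla\phi_{f_0}(\cdot-y)\|^2_{L^2}.
\end{equation}

\begin{proposition}\label{var}
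There exist $\delta_0>0$ and, for each $\eps>0$, a number $\eta(\eps)\in(0,1]$ such that
\[
\cH(g)\ge\cH_0+\eta(\eps)\un_{d(g,\cO)\ge\eps}
\]
for all $g\prec f_0$ with $\cK(g)<\infty$ and $D(\rho_g)\le\delta_0$.
\end{proposition}

\begin{proof}
We must show that $\cH(g)\ge\cH_0$ for such $g$, and that $\cH(g_n)\to\cH_0$ implies $d(g_n,\cO)\to0$. We start from the identity
\begin{equation}\label{expand}
\cH(g)-\cH_0=\int e_0(g-f_0)+\frac\kappa2\|\nabla\phi_g-\nabla\phi_{f_0}\|_{L^2}^2 .
\end{equation}

\step{Step 1: Control of the field.}
In case (E), both terms in \eqref{expand} are nonnegative, by \eqref{bathtub}. Hence $\cH(g)\ge\cH_0$, and $\int e_0(g_n-f_0)\to0$ along a minimizing sequence.

In case (G), we may assume $\cH(g)\le\cH_0+1$. As $g\le\Lambda$ and $\int g\le1$, the usual interpolation inequalities read $\|\rho_g\|_{L^{5/3}}^{5/3}\le C\cK(g)$ and $\|\nabla\phi_g\|_{L^2}^2\le C\cK(g)^{1/2}$. They show that $\rho_g$ is bounded in $L^{5/3}$. After a translation, $d(\rho_g,\rho_{f_0})\le2\delta_0$. By \eqref{short}, for all $\ell\le1$,
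\[
\tfrac12\|\nabla\phi_g-\nabla\phi_{f_0}\|_{L^2}^2\le\|\phi_g-\phi_{f_0}\|_{L^\infty}\le C\ell^{1/5}+C\ell^{-2}\delta_0 .
\]
So, for $\delta_0$ small, $g\ne0$ and \eqref{LMR} applies to $\phi_g$. By \eqref{bathtub},
\[
\cH(g)=\frac12\|\nabla\phi_g\|_{L^2}^2+\int\Big(\frac{|v|^2}2+\phi_g\Big)g\ge\cJ(\phi_g)\ge\cH_0 .
\]
Along a minimizing sequence, \eqref{LMR} gives $\nabla\phi_{g_n}\to\nabla\phi_{f_0}$ in $L^2$ after translations. By \eqref{expand}, we have again $\int e_0(g_n-f_0)\to0$.

\step{Step 2: Control of the density.}
Apply \eqref{bathtub} with $e=e_0$ and $f=f_0$. The functions $\Delta_{g_n}$ tend to $0$ in $L^1(-\infty,0)$. They are equicontinuous at each $s<0$, because $f_0,g_n\le\Lambda$ and the level sets of $e_0$ are negligible. Thus they tend to $0$ pointwise. Replacing $F$ by $\min(F,\Lambda)$, we may assume that $|dF|$ is a finite measure, supported in $(-\infty,e_*]$. Since $\|g_n\|_{L^2}\le\|f_0\|_{L^2}$,
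\[
\|g_n-f_0\|_{L^2}^2\le2\int f_0(f_0-g_n)=2\int\Delta_{g_n}(s)\,|dF|(s)\to0 .
\]
Finally $\{f_0>0\}$ has finite measure and $\int g_n\le\int f_0$, so $g_n\to f_0$ in $L^1$.
\end{proof}

\subsection{From densities to empirical measures}
Let $\cH^\ell$ be the energy $\cH$ in which $1/(4\pi|x|)$ is replaced by $w_\ell$, both in $\phi_f$ and in $\phi_\ext$. It makes sense for measures. For $g\prec f_0$, the Hardy--Littlewood--Sobolev inequality gives
\[
\iint\frac{\rho_g(x)\rho_g(y)}{|x-y|^2}dxdy\le C\|\rho_g\|_{L^{3/2}}^2\le C\|\rho_g\|_{L^{5/3}}^{5/3}\le C\cK(g).
\]
By \eqref{short}, we can therefore fix $C_0$, independent of $\ell$, such that the functional
\[
\cE_\ell(\mu)=\cH^\ell(\mu)+C_0\ell^{1/5}(1+\cK(\mu))
\]
satisfies $\cE_\ell(g)\ge\cH(g)$ for all $g\prec f_0$ with $\cK(g)<\infty$. Note also that $\cE_\ell(\mu)\ge\cK(\mu)-C/\ell$ for every probability measure $\mu$.

\begin{lemma}\label{coarse}
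Given $\eps,\sigma>0$ and $\ell\in(0,1]$, there is $\lambda\in(0,1]$ such that every probability measure $\mu$ with $[\mu]_\lambda\prec f_0$ and $D(\rho_\mu)\le\delta_0/3$ satisfies
\[
\cE_\ell(\mu)\ge\cH_0-\sigma+\eta(\eps/3)\un_{d(\mu,\cO)\ge\eps}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\mu_n$ with $\lambda_n\to0$, and $\cK(\mu_n)$ is bounded. Let $g_n=[\mu_n]_{\lambda_n}$. Write $\mu_n=\mu_n'+\nu_n$, where $\nu_n$ is proportional to $\mu_n$ on each cube and $\nu_n(Q)=\min(\mu_n(Q),\lambda_n^7)$. Then $g_n$ is obtained from $\mu_n'$ by moving mass inside the cubes. For $R,R'\ge1$, separating the velocities $|v|\le R'$ from the others, we find
\begin{equation}\label{spread}
\sup_y\rho_{\nu_n}(B(y,R))\le C(RR')^3\lambda_n+C/R'^2 .
\end{equation}
The left-hand side thus tends to $0$ for each $R$. Since $w_\ell$ is bounded and vanishes at infinity, $\|w_\ell*\rho_{\nu_n}\|_{L^\infty}\to0$. As $w_\ell$ is also Lipschitz,
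\begin{equation}\label{drop}
\cH(g_n)\le\cE_\ell(g_n)\le\cE_\ell(\mu_n)+o(1).
\end{equation}

Let $m_n=1-\int g_n$ be the mass of $\nu_n$, so that $d(\mu_n,g_n)\le m_n+o(1)$. The test function $1$ shows that $m_n\le d(g_n,\cO)$. Next, choose $f\in\cO$ almost optimal in $D(\rho_{\mu_n})$. Take a $1$-Lipschitz test function with values in $[0,1]$, equal to $1$ on the compact support of $\rho_f$ and supported in a ball of fixed radius. With \eqref{spread}, it shows that $m_n\le D(\rho_{\mu_n})+o(1)$. Hence
\[
D(\rho_{g_n})\le\tfrac23\delta_0+o(1),\qquad d(g_n,\cO)\ge\tfrac12d(\mu_n,\cO)-o(1).
\]
Proposition \ref{var} and \eqref{drop} now contradict the choice of $\mu_n$.
\end{proof}

\section{Study of the states of energy $O(N)$}\label{sec3}

For $r>0$, we introduce the pair functions
\[
\pi_r=\frac1{N^2}\sum_{j\ne k}e^{-|x_j-x_k|/r},\qquad\omega_r=\frac1{N^2}\sum_{j\ne k}e^{-|x_j-x_k|^2/r^2}\le C\pi_r .
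\]
Given $\ell$, we split $V=V_<+V_>$, with
\[
V_<=\frac{\kappa N}{4\pi^{3/2}}\int_0^\ell\omega_r\frac{dr}{r^2},\qquad
V_>=\frac{\kappa N}{4\pi^{3/2}}\int_\ell^\infty\omega_r\frac{dr}{r^2}=\frac\kappa N\sum_{j<k}w_\ell(x_j-x_k).
\]
Let $H^\ell$ be the operator $H$ with $1/(4\pi|x|)$ replaced everywhere by $w_\ell$.

\subsection{Consequences of the Pauli principle}

\begin{lemma}\label{pauli}
For all $r>0$ and $0<\ell\le1$,
\begin{equation}\label{pair}
\pi_r\le\pi_r^{5/6}\le Cr^2K/N,\qquad|H-H^\ell|\le C\ell^{1/5}(K+N).
\end{equation}
In particular, $|V_\ext+V|\le\frac14K+CN$ and $H\ge\frac12K-CN$.
\end{lemma}

\begin{proof}
We use the local exclusion argument of Dyson and Lenard \cite{DL}. Tile $\RR^3$ by cubes $Q$ of side $s$, and let $n_Q(x)$ be the number of particles in $Q$. The sum of the $n$ lowest Neumann eigenvalues of $Q$ is at least $cs^{-2}(n-1)_+^{5/3}$. On each product of $N$ cubes, a wave function is antisymmetric in the variables which share a cube. Therefore
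\[
K\ge c\hbar^2s^{-2}\sum_Q(n_Q-1)_+^{5/3}\ge c'\hbar^2s^{-2}\Big(\sum_Qn_Q(n_Q-1)\Big)^{5/6}.
\]
Two points at distance less than $s/2$ share a cube in one of the eight grids shifted by $\{0,s/2\}^3$. The number $M_s$ of ordered pairs at such a distance thus satisfies $M_s^{5/6}\le Cs^2\hbar^{-2}K$. Since $N^2\pi_r\le\sum_{n\ge0}e^{-n}M_{2(n+1)r}$, $\pi_r\le1$ and $t\mapsto t^{5/6}$ is subadditive, the first part of \eqref{pair} follows.

It gives $|V_<|\le C\ell K$. For the nuclei, we use the Lieb--Thirring inequality $\langle\Psi,K\Psi\rangle\ge cN\int\rho^{5/3}$, where $\rho$ is the law of $x_1$ in the normalized state $\Psi$ (see \cite{LSe}). With \eqref{short} and H\"older's inequality, this proves the second part of \eqref{pair}. The last assertions follow by fixing $\ell$ small, since $|H^\ell-K|\le CN/\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
Take $\delta=\delta_0/3$ and $\eta=\eta(\eps/3)$. By Lemma \ref{pauli}, $\langle\Phi_N,K\Phi_N\rangle\le CN$. Under $\PP_{\Phi_N}$, the law of $v_j$ is that of $p_j$ convolved with a centred density of variance $C\hbar$, and the positions are moved by at most $\sqrt\hbar$. Hence, for fixed $\ell$,
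\[
\EE_{\Phi_N}\cE_\ell(\mu_Z)\le N^{-1}\langle\Phi_N,H^\ell\Phi_N\rangle+C\ell^{1/5}+o(1)\le\cH_0+3\sigma+C'\ell^{1/5}+o(1).
\]
Choose $\ell$ with $C'\ell^{1/5}\le\sigma$, and then $\lambda$ by Lemma \ref{coarse}. As $\cE_\ell$ is bounded from below, that lemma gives
\[
\EE_{\Phi_N}\cE_\ell(\mu_Z)\ge\cH_0-\sigma+\eta\,\PP_{\Phi_N}(d(\mu_Z,\cO)\ge\eps)-o(1).
\]
The result follows by comparing the two bounds.
\end{proof}

\subsection{Operator bounds on a spectral subspace}
The bound $|V_<|\le C\ell K$ is too weak for the dynamics. To benefit from the exponent $5/6$ in \eqref{pair} we need higher moments, which we obtain by a weighted estimate of Agmon type \cite{Ag}. In this subsection, $P=\un(H\le EN)$ for some fixed $E$, and
\[
u_r=1+r^{-12/5}\pi_r .
\]

\begin{lemma}\label{moments}
Let $m>0$. For all $r\ge N^{-5/6}$ and all normalized $\Psi\in\mathrm{Ran}\,P$,
\[
\|u_r^m\Psi\|\le C_m,\qquad\|\bp(u_r^m\Psi)\|+\|u_r^m\bp\Psi\|\le C_m\sqrt N .
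\]
\end{lemma}

\begin{proof}
The weight $w=u_r^m$ is bounded, symmetric and Lipschitz. Since $\sum_j|\nabla_j\pi_r|\le2\pi_r/r$, we have $\hbar|\nabla w|\le C\hbar r^{-1}w\le C\sqrt N\,w$. Let $M=\|wP\|$. The vector $H\Psi$ lies in $\mathrm{Ran}\,P$ and has norm at most $CN$. The localization formula then gives
\[
\langle w\Psi,Hw\Psi\rangle=\mathrm{Re}\,\langle w\Psi,wH\Psi\rangle+\frac{\hbar^2}2\|\Psi\nabla w\|^2\le CNM^2 ,
\]
so $\langle w\Psi,Kw\Psi\rangle\le CNM^2$. By \eqref{pair}, $u_r^{5/6}\le1+CK/N$, whence $\int u_r^{5/6}|w\Psi|^2\le C_1M^2$. Splitting according to whether $u_r^{5/6}$ exceeds $2C_1$, we get $\|w\Psi\|^2\le C+M^2/2$. The supremum over $\Psi$ yields $M\le C$, and the other two bounds follow.
\end{proof}

\begin{proposition}\label{bounds}
Let $N^{-1/3}\le\ell\le1$ and $J=\frac12(\bp\cdot\nabla V_>+\nabla V_>\cdot\bp)$. Then $|\nabla V_>|^2\le C\ell^{-2}K$, and
\[
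\|V_<P\|\le CN\ell^{7/5},\qquad\|JP\|\le CN\ell^{-1/5},\qquad\big\||\nabla V_>|^2P\big\|\le CN\ell^{-2/5}.
\]
\end{proposition}

\begin{proof}
Let $\Psi\in\mathrm{Ran}\,P$ be normalized.

\step{Step 1: The short range part.}
Let $r_0=N^{-5/6}$. Since $\pi_r\le r^{12/5}u_r$, Lemma \ref{moments} shows that the scales $r\in[r_0,\ell]$ contribute at most $CN\int_0^\ell r^{2/5}dr\le CN\ell^{7/5}$ to $\|V_<\Psi\|$. The remaining scales are bounded by a constant times
\[
Y=N\int_0^{r_0}\pi_r\frac{dr}{r^2}=\frac1N\sum_{j\ne k}\frac{e^{-|x_j-x_k|/r_0}}{|x_j-x_k|}.
\]
By the Cauchy--Schwarz inequality and $\pi_{r_0}\le N^{-2}u_{r_0}$, we have $Y^2\le N^{-2}u_{r_0}\sum_{j\ne k}|x_j-x_k|^{-2}$. Hardy's inequality and Lemma \ref{moments} give
\[
\|Y\Psi\|^2\le CN^{-1}\hbar^{-2}\|\bp(u_{r_0}^{1/2}\Psi)\|^2\le C\hbar^{-2}.
\]
This is sufficient, since $\hbar^{-1}\le CN^{1/3}\le CN\ell^{7/5}$.

\step{Step 2: The force.}
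Let $m_j=\frac1N\sum_{k\ne j}e^{-|x_j-x_k|/r}$. We have $m_j\le1$, $\sum_jm_j=N\pi_r$ and, by the triangle inequality, $m_j^2\le\pi_r+1/N$. Moreover $|\nabla_j\omega_r|\le Cm_j/(Nr)$, so
\begin{equation}\label{grad}
|\nabla\omega_r|^2\le\frac C{Nr^2}\,\pi_r\max_jm_j .
\end{equation}
By \eqref{pair}, $|\nabla\omega_r|^2\le CK/N^2$. The Cauchy--Schwarz inequality in $r$ then gives $|\nabla V_>|^2\le C\ell^{-2}K$.

For $\ell\le r\le1$, we have $1/N\le r^{12/5}$, hence $\pi_r+1/N\le r^{12/5}u_r$. So \eqref{grad} gives $|\nabla\omega_r|\le CN^{-1/2}r^{4/5}u_r^{3/4}$. For $r\ge1$, we use $|\nabla\omega_r|\le CN^{-1/2}r^{-1}$. Altogether,
\begin{equation}\label{force}
|\nabla V_>|\le C\sqrt N\Big(1+\int_\ell^1r^{-6/5}u_r^{3/4}dr\Big).
\end{equation}
Lemma \ref{moments} yields $\|\nabla V_>\cdot\bp\Psi\|\le CN\ell^{-1/5}$. Squaring \eqref{force}, we get $|\nabla V_>|^2\le CN(1+\ell^{-1/5}\int_\ell^1r^{-6/5}u_r^{3/2}dr)$, which gives the last bound of the proposition. Finally, $J=\nabla V_>\cdot\bp-\frac{i\hbar}2\Delta V_>$ and $|\Delta\omega_r|\le Cr^{-2}\pi_r$, so that
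\[
\hbar\|(\Delta V_>)\Psi\|\le C\hbar N\ell^{-3/5}\le CN\ell^{-1/5}.\qedhere
\]
\end{proof}

\section{Control of the propagator}\label{sec4}

\subsection{Combinations of product unitaries}
Let $\cL$ be the unit ball of the bounded operators on $\mathfrak H_N$. Let $\cB\subset\cL$ be the closure, in the weak operator topology, of the absolutely convex hull of
\[
\{U^{\otimes N}:U\mbox{ unitary on }L^2(\RR^3)\}.
\]
The set $\cB$ is weakly compact and stable under products and adjoints.

Let $\beta\ge0$. Consider operators $B$ depending on $N$, and possibly on other parameters, with $\|B\|\le N^C$. We say that $B\in\cC^\beta$ if, for all $A,\delta>0$,
\begin{equation}\label{class}
B\in e^{N^{\beta+\delta}}\cB+N^{-A}\cL
\end{equation}
for $N$ large, uniformly in the other parameters. To prove that $B\in\cC^\beta$, it is enough to approximate it within $O(N^{-A})$ by an element of $\cC^{\beta+\delta}$, for all $A$ and $\delta$. The gauge of $\cB$ is a relative of the \emph{extent} used in the simulation of quantum circuits \cite{DK}. Item (iii) below adapts the truncated series method of \cite{BCCKS}. We write $\dG(b)=\sum_jb_j$ for a one-particle operator $b$, and
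\[
G=(K+N)^{-1/2}.
\]

\begin{lemma}\label{calculus}\
\begin{itemize}
\item[(i)] $\cC^\beta$ is stable under adjoints, products of two factors, and weak integrals against complex measures of total variation at most $N^C$.
\item[(ii)] A product of at most $CN^{\beta'}$ contractions of $\cC^\beta$ belongs to $\cC^{\beta+\beta'}$.
\item[(iii)] Let $h$ be self-adjoint on $L^2(\RR^3)$. Let $R(t)\in\cC^0$ be self-adjoint and norm continuous in $t\in[0,1]$, with $\|R(t)\|\le CN^\beta$. Then the propagator of $i\partial_t\Phi=(\dG(h)+R(t))\Phi$ from $0$ to $1$ belongs to $\cC^\beta$.
\item[(iv)] If $B=B^*\in\cC^0$, $\|B\|\le C$ and $\psi\in C_c^\infty(\RR)$ is fixed, then $\psi(B)\in\cC^0$.
\item[(v)] We have $\dG(b)\in CN\|b\|\cB$ and $G\in\cB$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) holds because the set in \eqref{class} is absolutely convex and weakly compact, and because $A$ and $\delta$ are arbitrary. For (ii), replacing each of $n$ contractions by its approximation causes an error of at most $(1+N^{-A})^n-1$.

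For (iii), cut $[0,1]$ into $\lceil CN^\beta\rceil$ equal intervals, and expand the propagator on each of them in a Dyson series. The term of order $n$ is $(-i)^n/n!$ times an average of products of $n$ contractions of $\cC^0$ and $n+1$ product unitaries. The terms with $n>N^\delta$ add up to $O(N^{-\infty})$, and the others to an element of $\cC^\delta$. The propagator on each interval is therefore in $\cC^0$, and we apply (ii).

For (iv), write $\psi(B)=\int\hat\psi(s)e^{isB}ds$. The range $|s|>N^\delta$ contributes $O(N^{-\infty})$, and the rest is in $\cC^\delta$ by (iii) and (i).

For (v), we may assume $b=b^*$ and $\|b\|=1$. Then $\dG(b)/N=\int\hat\psi(s)(e^{isb/N})^{\otimes N}ds$, where $\psi\in C_c^\infty$ is the identity on $[-1,1]$. Finally, by P\'olya's criterion, $t\mapsto(|t|+N)^{-1/2}$ is the Fourier transform of a positive measure of mass $N^{-1/2}$, and $e^{isK}$ is a product unitary.
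\end{proof}

From now on, the splitting length and the time step are
\[
\ell=N^{-20/81},\qquad\tau=N^{-32/81}.
\]
Since $\hbar$ is a constant times $N^{-27/81}$, this choice gives
\begin{equation}\label{expo}
N\ell^{7/5}=\tau N\ell^{-1/5}=N^{53/81},\qquad\frac\tau\hbar N^{53/81}+\Big(\frac{\tau N}{\hbar\ell}\Big)^{1/2}\le CN^{48/81}.
\end{equation}

\subsection{The long range phase}
Let $L=\lceil N^{\log N}\rceil$ and $\Sigma=[-L,L)^3$, and let $\Pi$ be the multiplication by $\un_{\Sigma^N}$. It belongs to $\cB$, being the average of $(\un_\Sigma+e^{is}\un_{\Sigma^c})^{\otimes N}$ over $s\in[0,2\pi]$.

\begin{proposition}\label{phase}
For $|s|\le\tau$, we have $e^{-isV_>/\hbar}\,\Pi\in\cC^{48/81}$.
\end{proposition}

\begin{proof}
We linearize the phase around the field of a small random sample of the particles. This is a use of Maurey's empirical method \cite{Pi}. Let $\beta=48/81$, and consider on measures the scalar product
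\[
\langle\mu,\nu\rangle_*=w_\ell(0)^{-1}\iint w_\ell(x-y)\,d\mu(x)\,d\nu(y).
\]
It satisfies $\|\delta_x\|_*=1$ and $\|\delta_x-\delta_y\|_*\le C|x-y|/\ell$. Up to a constant phase, $e^{-isV_>/\hbar}=e^{i\Theta\|\mu_x\|_*^2}$, where $|\Theta|\le CN^{2\beta}$ by \eqref{expo}.

\step{Step 1: A partition of unity.}
Tile $\Sigma$ by cubes of side $N^{-2}$. Their number is $M\le e^{C\log^2N}$. Let $m=\lceil N^\beta\rceil$. For an $m$-tuple $a=(Q_1,\dots,Q_m)$ of cubes, let $\nu_a$ be the empirical measure of their centres, and set
\[
P_a(x)=\prod_{l=1}^m\mu_x(Q_l),\qquad q_a(x)=\|\mu_x-\nu_a\|_*^2 .
\]
By Lemma \ref{calculus} (v), $P_a\in C^m\cB$. For fixed $x\in\Sigma^N$, the numbers $P_a(x)$ add up to $1$. They are the law of the cubes containing $m$ independent points $y_l$ drawn from $\mu_x$.

The variable $Y=\|\mu_x-\frac1m\sum\delta_{y_l}\|_*$ satisfies $\EE Y^2\le1/m$, and it changes by at most $2/m$ when one $y_l$ is changed. The bounded differences inequality \cite{McD} gives $\PP(Y>m^{-1/2}+t)\le e^{-mt^2/2}$. Moreover $q_a^{1/2}\le Y+C/N$. With $\eps=(\log N)^2/m$, we conclude that
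\begin{equation}\label{sample}
\sup_{x\in\Sigma^N}\sum_aP_a(x)\un_{q_a(x)>\eps}=O(N^{-\infty}).
\end{equation}

\step{Step 2: The quadratic remainder.}
Let $\Xi$ be a continuous centred Gaussian field with covariance $w_\ell(x-y)/w_\ell(0)$. The Hubbard--Stratonovich formula \cite{Hu}
\[
e^{-q_a/\eps}=\EE\exp\Big(i\sqrt{2/\eps}\int\Xi\,d(\mu_x-\nu_a)\Big)
\]
shows that $e^{-q_a/\eps}\in\cB$. Fix a real function $\psi\in C^\infty([0,1])$ equal to $-\log$ on $[1/e,1]$. The $k$-th derivative of $y\mapsto e^{i\Theta\eps\psi(y)}$ is bounded by $C_k(N^\beta\log^2N)^k$. Given $\delta>0$, Jackson's theorem provides a polynomial $\mathcal P$ of degree $n\le N^{\beta+\delta}$ which approximates this function within $O(N^{-\infty})$ on $[0,1]$. As $|\mathcal P|\le2$ on $[0,1]$, the moduli of its coefficients add up to at most $C^n$. Thus $\mathcal P(e^{-q_a/\eps})$ belongs to $C^n\cB$, is bounded by $2$, and equals $e^{i\Theta q_a}+O(N^{-\infty})$ where $q_a\le\eps$.

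\step{Step 3: Summation.}
We have $\|\mu_x\|_*^2=q_a+2\langle\mu_x,\nu_a\rangle_*-\|\nu_a\|_*^2$. By \eqref{sample}, the function
\[
\Pi\sum_aP_a\,e^{i\Theta(2\langle\mu_x,\nu_a\rangle_*-\|\nu_a\|_*^2)}\,\mathcal P(e^{-q_a/\eps})
\]
differs from $\Pi e^{i\Theta\|\mu_x\|_*^2}$ by $O(N^{-\infty})$, uniformly in $x$. The middle factor is a constant phase times a product unitary. The sum therefore belongs to $(CM)^mC^n\cB\subset e^{N^{\beta+2\delta}}\cB$.
\end{proof}

\subsection{The dynamics after removal of the phase}

\begin{proposition}\label{gauge}
Let $\chi\in C_c^\infty(\RR)$. Then $\chi(H/N)\in\cC^0$. For $|s|\le\tau$, there are unitary operators $\cU_s\in\cC^{48/81}$ such that
\[
e^{-isH/\hbar}\chi(H/N)=e^{-isV_>/\hbar}\,\cU_s\,\chi(H/N).
\]
\end{proposition}

\begin{proof}
Conjugation by $e^{isV_>/\hbar}$ changes $\bp$ into $\bp-s\nabla V_>$, so
\[
H_s:=e^{isV_>/\hbar}He^{-isV_>/\hbar}=K+V_\ext+V_>+R_s,\qquad R_s=V_<-sJ+\frac{s^2}2|\nabla V_>|^2 .
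\]

\step{Step 1: Approximation of the individual terms.}
Let $S$ be one of $V_\ext$, $V_<$, $V_>$, $J$ and $|\nabla V_>|^2$. By Hardy's inequality, $\|SG\|\le N^C$. We claim that for every $A$ there is a bounded self-adjoint operator $S'$ with
\begin{equation}\label{tame}
S'\in N^{C_A}\cB,\qquad\|(S-S')G^2\|\le N^{-A}.
\end{equation}
Expand $w_\ell$ as a Fourier integral. Since $\nabla w_\ell(0)=0$, the operators $V_>$ and $|\nabla V_>|^2$ are, up to an additive constant, integrals of products of two or three operators $\dG(e^{i\xi\cdot x})$. The measures involved have total variation at most $N^C$, so we can take $S'=S$ by Lemma \ref{calculus} (v).

For $V_<$ and $V_\ext$, replace $1/(4\pi|x|)$ by $w_\varrho$, where $\varrho$ is a large negative power of $N$, and argue in the same way. By \eqref{short} and the embedding $H^2(\RR^3)\subset L^\infty$, the error in \eqref{tame} is at most $N^C\varrho^{1/2}$.

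For $J$, replace each $p_j$ by $p_j'=p_j\un_{|p_j|\le1/\varrho}$. Multiplication by $\nabla_jV_>$ has norm at most $N^C$ on the domain of $K$, and $\|(p_j-p_j')G^2\|\le2\varrho$. The error is thus at most $N^C\varrho$. The new operator is an integral of the products $\dG(e^{-i\xi\cdot x})\dG(e^{i\xi\cdot x}\xi\cdot p')$ and of their adjoints. This proves \eqref{tame}.

Since $S-S'$ is symmetric, interpolation between $(S-S')G^2$ and its adjoint gives $\|G(S-S')G\|\le N^{-A}$. Hence $GSG\in\cC^0$.

\step{Step 2: Energy cutoffs belong to $\cC^0$.}
By Proposition \ref{bounds}, $s^2|\nabla V_>|^2\le C(\tau/\ell)^2K$, and $\tau/\ell\to0$. With Lemma \ref{pauli}, this provides a constant $C_2$ such that, for $N$ large,
\[
\tfrac14(K+N)\le H_s+C_2N\le C(K+N).
\]
The operator $T_s=G(H_s+C_2N)G$ has its spectrum in $[\frac14,C]$. It belongs to $\cC^0$ by Step 1, since $GKG=1-NG^2$. Lemma \ref{calculus} (iv) gives $T_s^{-1}\in\cC^0$, and therefore
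\[
N(H_s+C_2N)^{-1}=NGT_s^{-1}G\in\cC^0 .
\]
This operator has norm at most $4$. For $\zeta\in C_c^\infty(\RR)$, the operator $\zeta(H_s/N)$ is a fixed smooth function of it. So $\zeta(H_s/N)\in\cC^0$, and the case $s=0$ is the first assertion.

\step{Step 3: A bounded generator.}
Choose $\zeta$ with values in $[0,1]$ and equal to $1$ on the support of $\chi$, and set $\zeta_s=\zeta(H_s/N)$. We have
\[
R_s\zeta_s=e^{isV_>/\hbar}\Big(V_<-sJ-\frac{s^2}2|\nabla V_>|^2\Big)\zeta(H/N)\,e^{-isV_>/\hbar}.
\]
This is norm continuous in $s$. By Proposition \ref{bounds} and \eqref{expo}, $\|R_s\zeta_s\|\le CN^{53/81}$.

Next, $\|G^{-1}\zeta_s\|\le C\sqrt N$ by Step 2. Writing $K=H_s-V_\ext-V_>-R_s$, we deduce $\|G^{-2}\zeta_s\|\le N^C$. Then \eqref{tame} and Step 2 imply $R_s\zeta_s\in\cC^0$. The bounded self-adjoint operator
\[
\widetilde R_s=R_s\zeta_s+(R_s\zeta_s)^*-\zeta_sR_s\zeta_s
\]
thus belongs to $\cC^0$ and has norm at most $CN^{53/81}$. It satisfies $\widetilde R_s\Phi=R_s\Phi$ whenever $\zeta_s\Phi=\Phi$.

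Let $\cU_s$ be the propagator of $i\hbar\partial_s\Phi=(K+V_\ext+\widetilde R_s)\Phi$, with $\cU_0=1$. Since $K+V_\ext$ is of the form $\dG(h)$, Lemma \ref{calculus} (iii) applies after rescaling time. By \eqref{expo}, it gives $\cU_s\in\cC^{48/81}$.

Finally, let $\Psi\in\mathrm{Ran}\,\chi(H/N)$ and $\Phi(s)=e^{isV_>/\hbar}e^{-isH/\hbar}\Psi$. Then $\zeta_s\Phi(s)=\Phi(s)$, so
\[
i\hbar\partial_s\Phi=(H_s-V_>)\Phi=(K+V_\ext+\widetilde R_s)\Phi .
\]
By uniqueness, $\Phi(s)=\cU_s\Psi$.
\end{proof}

\section{Proof of Theorem \ref{thmcas}}\label{sec5}

We first treat the elements of $\cB$.

\begin{lemma}\label{LD}
Under Assumption \ref{hypO}, for each $\lambda\in(0,1]$ there is $c>0$ such that, for $N$ large,
\[
\sup_{B\in\cB}\|\un_{Z\notin\cM_\lambda}\sT B\Omega\|\le e^{-cN}.
\]
Moreover, $d(\mu_Z,f_0)\to0$ in probability under $\PP_\Omega$.
\end{lemma}

\begin{proof}
The norm to be estimated is a weakly lower semicontinuous seminorm of $B$, so it suffices to consider $B=U^{\otimes N}$. Define
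\[
g_U(z)=(2\pi\hbar)^{-3}\int|\langle\varphi_z,U\varphi_{z'}\rangle|^2f_0(z')\,dz' .
\]
The kernel has integral $1$ in each variable, so $g_U\prec f_0$ by Jensen's inequality. For $S\subset\RR^6$, the operator $b_S=(2\pi\hbar)^{-3}\int_S|\varphi_z\rangle\langle\varphi_z|dz$ satisfies $0\le b_S\le1$. Assumption \ref{hypO} (i) gives, for $0\le s\le1$,
\[
\EE_{B\Omega}(1+s)^{N\mu_Z(S)}=\langle\Omega,(1+sU^*b_SU)^{\otimes N}\Omega\rangle\le\exp\Big(Ns\int_Sg_U+N\eps_N\Big).
\]
Let $0<\eta\le1$. Taking $s=\eta/2$ and using $\log(1+s)\ge s-s^2/2$, we get
\begin{equation}\label{chernoff}
\PP_{B\Omega}\Big(\mu_Z(S)>\int_Sg_U+\eta\Big)\le e^{N\eps_N-N\eta^2/4}.
\end{equation}

Now let $\eta=\lambda^7/2$, and sort the cubes of side $\lambda$ into classes. Each cube of $g_U$-mass larger than $\eta/2$ forms a class. The other cubes are grouped into classes of mass at most $\eta$, all but one having mass at least $\eta/2$. There are at most $2/\eta+1$ classes, and we apply \eqref{chernoff} to each of them. Outside an event of exponentially small probability, uniformly in $U$, we obtain
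\[
\mu_Z(Q)\le\int_Qg_U+\lambda^7\qquad\mbox{for all }Q .
\]
Then $[\mu_Z]_\lambda$ is bounded by the average of $g_U$ on each cube. By Jensen's inequality again, $[\mu_Z]_\lambda\prec f_0$.

For $U=1$, the function $g_U$ is the convolution of $f_0$ with an approximate identity at scale $\sqrt\hbar$, so it tends to $f_0$ in $L^1$. Applying \eqref{chernoff} to $S$ and to its complement, we see that $\mu_Z(S)\to\int_Sf_0$ in probability for every $S$. This implies the last assertion.
\end{proof}

We can now prove the theorem. By Assumption \ref{hypO} (iii) and Lemma \ref{pauli}, $\|\bp\,e^{-itH/\hbar}\Omega\|\le N^C$ for all $t$. Since $\frac i\hbar[H,x]=\bp$, it follows that $\||x|e^{-itH/\hbar}\Omega\|\le N^C(1+|t|)$. Writing $\chi(H/N)$ as a Fourier integral, we obtain the same bound for $\Psi(t)$. In view of the size of $L$,
\begin{equation}\label{box}
\sup_{|t|\le N^\alpha}\|(1-\Pi)\Psi(t)\|=O(N^{-\infty}).
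\end{equation}

Let $|t|\le N^\alpha$, $n=\lceil N^\alpha/\tau\rceil$ and $s=t/n$. By Propositions \ref{phase} and \ref{gauge}, the contraction $W=e^{-isV_>/\hbar}\Pi\,\cU_s$ belongs to $\cC^{48/81}$, and $W\Psi(t')=\Pi\Psi(t'+s)$ for every $t'$. A telescoping sum and \eqref{box} give
\[
\Psi(t)=W^n\chi(H/N)\Omega+O(N^{-\infty}).
\]
By Lemma \ref{calculus} (i) and (ii), $W^n\chi(H/N)\in\cC^\beta$ with
\[
\beta=\frac{48}{81}+\frac{32}{81}+\alpha<1 .
\]
Choose $\delta>0$ with $\beta+\delta<1$. For every $A$, Lemma \ref{LD} yields
\[
\|\un_{Z\notin\cM_\lambda}\sT\Psi(t)\|\le e^{N^{\beta+\delta}-cN}+O(N^{-A}),
\]
uniformly for $|t|\le N^\alpha$. This is the first assertion. The second one follows from Assumption \ref{hypO} (ii), by choosing $\chi=1$ on $[-C,\cH_0+1]$.\qed

\section*{Appendix}

We construct states which satisfy Assumption \ref{hypO}. Let $f_N\le\Lambda$ be probability densities supported in $\{|z|\le\log N\}$, with $\|(1+|v|^2)(f_N-f_0)\|_{L^1}\to0$. The operator $\gamma_N=N\int f_N(z)|\varphi_z\rangle\langle\varphi_z|dz$ satisfies $0\le\gamma_N\le1$ and $\Tr\gamma_N=N$. Fill each eigenfunction of $\gamma_N$ independently, with probability equal to its eigenvalue, and form the Slater determinant of the filled orbitals. The resulting mixture is the quasi-free state associated with $\gamma_N$, and we denote its expectation by $\EE$. Let $\Omega$ be this mixture conditioned on having exactly $N$ particles.

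\medskip\noindent{\bf Lemma A.} {\em These states $\Omega$ satisfy Assumption \ref{hypO}.}

\begin{proof}
The number of particles is a sum of independent Bernoulli variables, with mean $N$ and variance at most $N$. When the mean of such a sum is an integer, it is also its most probable value \cite{Da}. By Chebyshev's inequality, the conditioning event has probability at least $c/\sqrt N$. Conditioning therefore multiplies the expectation of a nonnegative observable by at most $C\sqrt N$.

This gives (iii). The operator which equals $(1+b)^{\otimes n}$ on $n$-particle states has expectation $\det(1+\gamma_Nb)\le e^{\Tr(\gamma_Nb)}$. Since $\Tr|\gamma_N-\gamma|\le N\|f_N-f_0\|_{L^1}$, we get (i).

For (ii), let $\lesssim$ denote an inequality up to a power of $\log N$. The density $\rho_N(x)=\gamma_N(x,x)/N$ satisfies $\rho_N\lesssim1$ and tends to $\rho_{f_0}$ in $L^1\cap L^{5/3}$. Let $h=-\frac{\hbar^2}2\Delta+\phi_\ext$. The mean of $\dG(h)/N$ tends to $\cK(f_0)+\int\phi_\ext\rho_{f_0}$, and its variance is at most $N^{-2}\Tr(h\gamma_Nh)\lesssim1/N$.

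It remains to treat $S=N^{-2}\sum_{j\ne k}|x_j-x_k|^{-1}$. Let $I_N=\iint\rho_N(x)\rho_N(y)|x-y|^{-1}dxdy$, which converges to the same integral for $\rho_{f_0}$. The correlation functions of the positions are $\det(\gamma_N(x_j,x_k))\le\prod_jN\rho_N(x_j)$. Hence $\EE S^2-I_N^2\lesssim1/N$. Moreover,
\[
I_N-\EE S=\frac1{N^2}\iint\frac{|\gamma_N(x,y)|^2}{|x-y|}\,dxdy\lesssim N^{-2/3}.
\]
Here we used $|\gamma_N(x,y)|^2\le N^2\rho_N(x)\rho_N(y)$ for $|x-y|\le N^{-1/3}$, and $\Tr\gamma_N^2\le N$ for the other pairs. Thus $\EE(S-I_N)^2\lesssim N^{-2/3}$. Both mean square errors still tend to $0$ after multiplication by $\sqrt N$. We conclude that $\|(H/N-\cH_0)\Omega\|\to0$, which implies (ii).
\end{proof}

\end{document}
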